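\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{ques}{Question}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\title{CAT(0) groups without finite dimensional models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a torsion-free group which acts geometrically on a CAT(0) space, but only on infinite dimensional ones. In particular it acts geometrically neither on a CAT(0) polyhedral complex nor on a geodesically complete CAT(0) space. Moreover, there are closed aspherical manifolds in every dimension $n\geq 35$ whose fundamental groups have the same properties.
\end{abstract}
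\maketitle

\section{Introduction}

\subsection{Context}
The fundamental group of a closed Riemannian manifold of nonpositive curvature acts on a space with two kinds of properties:
\begin{enumerate}
\item it is CAT(0);
\item it is finite dimensional, triangulable and geodesically complete.
\end{enumerate}
The definition of a CAT(0) group retains only the first. It is a basic open question whether any of the properties in (2) can always be recovered by changing the space.

Coarse versions of them do hold. Swenson \cite{Sw} proved that the boundary of a CAT(0) group is finite dimensional, and Ontaneda \cite{On} that geodesics extend up to a bounded error. The exact versions have had to be imposed as hypotheses. Bartels and L\"uck \cite{BL} proved the Borel conjecture for groups acting on finite dimensional CAT(0) spaces, a restriction later removed in \cite{KR}. Geodesic completeness underlies the local theory of \cite{LN} and much of the structure theory of \cite{CM}.

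There were two indications that the answer could be negative. Bridson \cite{Br} and Brady and Crisp \cite{BC} found groups of geometric dimension two whose CAT(0) dimension is three. Burger, Iozzi and Monod \cite{BIM} and Monod and Py \cite{MP} found exotic cocompact CAT(0) spaces inside infinite dimensional hyperbolic space, but the groups involved also act on trees or on ordinary hyperbolic spaces. The hyperbolic group recently announced in \cite{OA} is of a different nature, as it acts geometrically on no CAT(0) space at all. To our knowledge, no CAT(0) group was known for which even one of the properties in (2) is unattainable.

\subsection{Models}
An action is {\em geometric} if it is isometric, proper and cocompact. A length space with such an action is complete and proper (\cite{BH}, I.8.4).

\begin{df}
A {\em model} of a group is a CAT(0) space endowed with a geometric action of that group.
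\end{df}

Dimension means covering dimension. A CAT(0) space is {\em geodesically complete} if each geodesic segment extends to a line.

\subsection{Expansions}
We recall the theorem of Adiprasito and Funar \cite{AF} that collapsible polyhedra carry CAT(0) cubical metrics (for the compact case see also \cite{vdV}). They build the metric one expansion at a time. Each stage stays convex in the next, and the link condition is secured by subdividing in order of dimension. Thus an expansion, which leaves the fundamental group unchanged, can be realized within nonpositive curvature.

Expansions appear twice below. First, we expand the vertices of a tree into tetrahedra of size $2^{-n}$, in a way which cannot be detected at large scale. The expansions for all $n$ can be superposed in one cocompact space, and finitely many relations suffice to make this superposition compulsory. Second, we extend the inductive construction of \cite{AF} from cubes to nested convex subsets of an arbitrary CAT(0) space. This lets us apply the Davis reflection trick in the absence of polyhedra.

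\subsection{The main results}

\begin{thm}\label{thm:group}
There is a torsion-free group $G$, with a finite classifying space of dimension $17$, which has a model, and all of whose models contain topological balls of every dimension.
\end{thm}

The group $G$ is an explicit multiple HNN extension of a right-angled Artin group.

\begin{thm}\label{thm:manifold}
For every $n\geq 35$ there is a closed aspherical $n$-manifold whose fundamental group has a model, and all of whose models contain topological balls of every dimension.
\end{thm}

\begin{cor}\label{cor}
The groups of Theorems \ref{thm:group} and \ref{thm:manifold} have no finite dimensional model, no model which is a locally finite polyhedral complex, and no geodesically complete model.
\end{cor}

In particular the manifolds of Theorem \ref{thm:manifold} carry no locally CAT(0) metric. In dimension four, the manifolds of Davis \cite{D1} have CAT(0) fundamental groups and by \cite{LNS} carry no such metric either. Their groups do, however, have four dimensional cubical models.

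\subsection{Comments and questions}
The delicate point in the construction of a model is to bound a convex hull. This cannot be taken for granted, since even three points may have a noncompact closed convex hull \cite{Go,Ly}. In Section \ref{variations} we show that a small change in our expansions produces a quasiconvex subgroup of a CAT(0) group which acts cocompactly on no convex set.

Our proof relies on direct products and on all the relations of $G$, which leaves two questions.

\begin{ques}
Does every hyperbolic CAT(0) group have a finite dimensional model?
\end{ques}

\begin{ques}
Does some subgroup of finite index in $G$ have a finite dimensional model?
\end{ques}

\section{Preliminaries}

\subsection{Gluing}
We write $\lambda X$ for the space $X$ with distances multiplied by $\lambda$, and $|g|$ for the translation length of an isometry $g$. Products carry the $\ell^2$ metric. Geodesics have constant speed, possibly zero. A map is {\em affine} if it sends geodesics to geodesics. The components of an isometric embedding of a geodesic space into a product are affine (\cite{BH}, I.5.3).

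\begin{lem}[\cite{BH}, II.11.1, II.11.3, II.11.13]\label{glue}
\begin{enumerate}
\item CAT(0) spaces glued in the pattern of a tree, by isometries between complete convex subspaces, form a CAT(0) space.
\item Let $M$ and $A$ be compact locally CAT(0) spaces. Attaching $A\times[0,1]$ to $M$ by two local isometries $A\to M$ yields a locally CAT(0) space.
\end{enumerate}
\end{lem}

\subsection{Minimal subspaces}
Let $H$ act by isometries on a proper CAT(0) space $X$. A {\em minimal subspace} for $H$ is a nonempty closed convex invariant set which contains no smaller one. An invariant continuous convex function is constant on a minimal subspace, as one sees from its sublevel sets. The next two lemmas are of a standard kind (cf.\ \cite{Mo,CM,Ru}).

\begin{lem}\label{minimal}
Let $D\subset X$ be nonempty, closed, convex and $H$-invariant.
\begin{enumerate}
\item If $A$ is minimal, the projection $A\to D$ is an equivariant isometric embedding. If $D$ is minimal too, it is onto, and the convex hull of $A\cup D$ is $A\times[0,d(A,D)]$.
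\item If $H$ is cocompact on some nonempty closed convex set $C$, then $D$ contains a minimal subspace on which $H$ is cocompact.
\end{enumerate}
\end{lem}
\begin{proof}
The function $d(\cdot,D)$ is constant on $A$. If it is nonzero, two points of $A$ and their projections form a quadrilateral with all angles at least $\pi/2$, hence a flat rectangle (\cite{BH}, II.2.11). The rest of (1) is the sandwich lemma (\cite{BH}, II.2.12).

For (2), intersect $D$ with a large closed neighborhood of $C$. The result is nonempty, closed, convex and cocompact. Its nonempty invariant subsets all meet one compact set, so Zorn's lemma applies.
\end{proof}

\begin{lem}\label{split}
Let $X$ be a model of $\Gamma$ and let $R=R_1\times\cdots\times R_k\subset\Gamma$. Assume that each $R_i$ is finitely generated, has infinitely many ends, and is the centralizer in $\Gamma$ of a finite set. Then $X$ contains a closed convex $R$-invariant subspace $Y_1\times\cdots\times Y_k$, where $R_i$ acts geometrically and minimally on $Y_i$ and trivially on the other factors.
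\end{lem}
\begin{proof}
The centralizer of a finite set $S$ is cocompact on the closed convex set
\[\{x;\ d(x,sx)\leq r \text{ for all } s\in S\},\]
which is nonempty for large $r$. Indeed, if $g^{-1}$ moves a point of this set into a fixed compact set, there are only finitely many possibilities for the tuple $(g^{-1}sg)_{s\in S}$. Thus Lemma \ref{minimal}(2) applies to each $R_i$.

We show by induction on $k$ that each nonempty closed convex $R$-invariant set $D$ contains a product as claimed. Let $\mathcal M$ be the set of minimal subspaces for $R_1$ in $D$, and fix $Y_1\in\mathcal M$. An isometry of $Y_1$ commuting with $R_1$ has constant displacement. If it were nontrivial, $Y_1$ would split off a line (\cite{BH}, II.6.15) and would have at most two ends. Hence for each $A\in\mathcal M$ there is exactly one equivariant isometry $\pi_A:Y_1\to A$. By Lemma \ref{minimal}(1),
\[d(\pi_A(y),\pi_{A'}(y'))^2=d(y,y')^2+d(A,A')^2.\]
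So the union of the members of $\mathcal M$ is isometric to $Y_1\times\mathcal M$. It is convex, because the slices of the hull of $A\cup A'$ belong to $\mathcal M$. It is closed, because a limit of maps $\pi_A$ is an equivariant isometric embedding.

If $g\in R_2\times\cdots\times R_k$, uniqueness gives $g\pi_A=\pi_{gA}$, so $g$ acts trivially on the factor $Y_1$. We conclude by applying the induction hypothesis to a slice $\{y\}\times\mathcal M$.
\end{proof}

\section{The group $G$}\label{group}

\subsection{Presentation}
Let $F$ be free on $f_1,f_2$, and let $B=\Z^3*\langle t\rangle$, where $\Z^3$ has basis $a,b,c$ and is written multiplicatively. Define injective homomorphisms
\begin{align*}
\varphi&:F\to F, & \varphi(f_i)&=f_i^2,\\
\psi&:B\to B, & \psi(v)&=v^2\ \ (v\in\Z^3),\qquad \psi(t)=t^2,\\
\iota&:F\to B, & \iota(f_1)&=g_1:=atb^{-1},\qquad \iota(f_2)=g_2:=ct.
\end{align*}
Put $R=F^5\times B^4$. We write $f^{(i)}$ and $g^{(i)}$ for the copies of $f\in F$ and $g\in B$ in the $i$-th factor of their kind.

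\begin{df}
The group $G$ is the HNN extension of $R$ with nine stable letters, which conjugate, for all $f\in F$ and $g\in B$:
\begin{enumerate}
\item[(i)] $f^{(1)}$ to $f^{(i)}$ for $2\leq i\leq5$, and $g^{(1)}$ to $g^{(i)}$ for $2\leq i\leq4$;
\item[(ii)] $g^{(1)}g^{(2)}g^{(3)}g^{(4)}$ to $\psi(g)^{(1)}$;
\item[(iii)] $f^{(1)}f^{(2)}f^{(3)}f^{(4)}f^{(5)}$ to $\varphi(f)^{(1)}\iota(f)^{(1)}$.
\end{enumerate}
\end{df}

The associated graph of spaces is a finite classifying space of dimension $5+4\cdot3=17$. In particular $G$ is torsion-free. Let $R_1,\dots,R_9$ be the factors of $R$, and let $R^i$ be the product of those other than $R_i$.

\begin{lem}\label{centralizer}
The centralizer of $R^i$ in $G$ is $R_i$.
\end{lem}
\begin{proof}
The group $R^i$ contains $\Z^4$, whereas the edge groups $F$ and $B$ do not. So $R^i$ fixes a single vertex of the Bass--Serre tree, and its centralizer lies in $R$. The claim follows because $F$ and $B$ have trivial center.
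\end{proof}

\subsection{Standard spaces}
A {\em standard space} is the universal cover of the wedge of a flat $3$-torus and a circle, with any choice of flat metric and of length. It is a model of $B$. Its vertices are identified with $B$. Each vertex lies in one flat and in one $t$-line, and separates them. We denote by $K$ the tetrahedron with vertices $1,a,b,c$ in the flat through $1$.

The $g_1$-translates of $[b,a]\cup[a,at]$ form an axis $L_1$ of $g_1$, and the $g_2$-translates of $[1,c]\cup[c,ct]$ form an axis $L_2$ of $g_2$. We parametrize them so that $L_i(u+1)=g_iL_i(u)$. Since $L_i$ runs through $t$-edges, no other line is parallel to it. Hence it is the only axis of each positive power of $g_i$.

\section{Necessary conditions for models}
This section is devoted to the following statement, which applies to $\Gamma=G$ by Lemma \ref{centralizer}.

\begin{prop}\label{necessary}
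Let $\Gamma$ be a group containing $G$, in which the centralizer of $R^i$ is $R_i$ for each $i$. Then every model $X$ of $\Gamma$ contains topological balls of every dimension.
\end{prop}

\subsection{Models are self-similar}

\begin{lem}\label{selfsimilar}
There are minimal models $Y$ of $F$ and $W$ of $B$, isometric to convex subsets of $X$, together with:
\begin{enumerate}
\item an isometric embedding $h:2W\to W$ such that $h(gx)=\psi(g)h(x)$;
\item Lipschitz affine maps $j_1:Y\to Y$ and $j_2:Y\to W$ such that $j_1(fy)=\varphi(f)j_1(y)$ and $j_2(fy)=\iota(f)j_2(y)$.
\end{enumerate}
\end{lem}
\begin{proof}
Consider the product given by Lemma \ref{split}. Its coordinate slices are minimal subspaces for the $R_i$. By the relations (i) and Lemma \ref{minimal}(1), factors of the same kind are equivariantly isometric. So the product can be written $Y^5\times W^4$.

The diagonal of a slice $Y^5$ is a minimal subspace for the diagonal copy of $F$, isometric to $\sqrt5\,Y$. The stable letter of (iii) carries it to a minimal subspace for the group of the elements $\varphi(f)^{(1)}\iota(f)^{(1)}$. That group also preserves a slice $Y\times W$. Projecting, we obtain from Lemma \ref{minimal}(1) an equivariant isometric embedding
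\[(j_1,j_2):\sqrt5\,Y\to Y\times W.\]
The same argument with (ii) gives $h$.
\end{proof}

\subsection{Self-similarity forces rigidity}

\begin{lem}\label{rigid}
The model $W$ is a standard space.
\end{lem}
\begin{proof}
Since $h(W)$ is convex and $\psi(B)$-invariant, $|\psi(g)|=2|g|$ for all $g\in B$. Let $r:W\to W$ be the projection onto $h(W)$ followed by $h^{-1}$. It is $\frac12$-Lipschitz and satisfies $r(\psi(g)x)=gr(x)$. Let $w$ be its fixed point. If $g\in\Z^3$ or $g=t$, then $r^n(g^{2^n}w)=gw$, so that
\[d(w,gw)\leq 2^{-n}d(w,g^{2^n}w)\longrightarrow |g|.\]
Hence $w$ lies on an axis of $t$. By the flat torus theorem (\cite{BH}, II.7.1), it also lies in a flat $E$ on which $\Z^3$ acts as a lattice of translations.

The orbit map of $w$ is a quasi-isometry from the Cayley graph of $B$ to $W$. So there is a constant $C$ such that any geodesic $[\gamma'w,\gamma''w]$ is followed within distance $C$ by the image of an edge path from $\gamma'$ to $\gamma''$. If the vertex $\gamma$ separates $\gamma'$ from $\gamma''$, it follows that
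\[d(\gamma'w,\gamma''w)\geq d(\gamma'w,\gamma w)+d(\gamma w,\gamma''w)-2C.\]
Let $1\neq v\in\Z^3$ and $\varepsilon=\pm1$. Applying this inequality at the successive syllables of a large power of $v^{-N}t^{\varepsilon N}$, we find
\[|v^{-N}t^{\varepsilon N}|\geq N(|v|+|t|)-4C.\]
For $N=2^n$ the left hand side equals $2^n|v^{-1}t^\varepsilon|$. Letting $n\to\infty$ gives
\[d(vw,t^\varepsilon w)\geq |v^{-1}t^\varepsilon|\geq|v|+|t|.\]
Thus $[vw,w]\cup[w,t^\varepsilon w]$ is a geodesic. The segments $[w,vw]$ have dense union in $E$. Therefore $d(p,q)=d(p,w)+d(w,q)$ for all $p\in E$ and $q\in[t^{-1}w,tw]$.

Take the standard space with the flat metric of $E$ and the length $|t|$. We have shown that its equivariant map to $W$ sending $1$ to $w$ is locally isometric. It is then an isometric embedding, and it is onto by minimality.
\end{proof}

\subsection{Models need infinite dimension}

\begin{proof}[Proof of Proposition \ref{necessary}]
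The maps $q_n=j_2\circ j_1^n:Y\to W$, $n\geq0$, are Lipschitz and affine, and satisfy $q_n(f_iy)=g_i^{2^n}q_n(y)$. Choose an axis $A_i$ of $f_i$ in $Y$, with $A_i(s+1)=f_iA_i(s)$. Its image under $q_n$ is an axis of $g_i^{2^n}$. Hence there are constants $o_{i,n}$ with
\[q_n(A_i(s))=L_i(2^ns+o_{i,n}).\]

Fix $N\geq1$. The set
\[D=\{y\in Y;\ q_n(y)\in L_1 \text{ for } 0\leq n<N\}\]
is convex, and the map
\[\Lambda:D\to\R^N,\qquad \Lambda(y)=\big(2^{-n}L_1^{-1}(q_n(y))\big)_{0\leq n<N}\]
is affine. We will show that its image affinely spans $\R^N$.

Any ray in $W$ asymptotic to $L_1(+\infty)$ eventually runs along $L_1$, because of the cut points on $L_1$. If it starts at $x$ and has the speed of $L_1$, it equals $L_1(u-\beta(x))$ at large times $u$, and this defines a function $\beta$ on $W$. For $y\in Y$, let $\rho_y$ be the ray from $y$ asymptotic to $A_1(+\infty)$, with the speed of $A_1$. Then $q_n\circ\rho_y$ is a ray at bounded distance from $q_n\circ A_1$. So for all large $s$ we have $\rho_y(s)\in D$ and
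\begin{equation}\label{eq:flow}
\Lambda(\rho_y(s))=\big(s-2^{-n}\beta(q_n(y))\big)_{0\leq n<N}.
\end{equation}

We take $y$ on $A_2$. Put $\theta(u)=\beta(L_2(u))$. Each ray from $L_2$ to $L_1(+\infty)$ passes through the vertex $a$, so
\[\theta(u)=d(L_2(u),a)/|g_1|+\text{constant}.\]
Let $J$ be the parameter interval of the segment $[1,c]\subset L_2$. The function $\theta$ is strictly convex on $J$, since $1,c,a$ are not collinear in their flat. It is affine on each component of $\R\setminus J$, since $1$ and $c$ are cut points.

We claim that no nontrivial combination
\[\sum_{n<N}\alpha_n\,\theta(2^n\sigma+o_{2,n})\]
is constant in $\sigma$. Its $n$-th term is locally affine outside a closed interval $J_n$ of length $2^{-n}|J|$. Let $m$ be the least index with $\alpha_m\neq0$. The intervals $J_{m+1},\dots,J_{N-1}$ have total length less than that of $J_m$, so some open subinterval of $J_m$ misses them all. There the $m$-th term is strictly convex or strictly concave, and the other terms are affine. This proves the claim.

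By the claim, there are $N+1$ points $y$ on $A_2$ for which the vectors $(2^{-n}\beta(q_n(y)))_{n<N}$ are affinely independent. Using \eqref{eq:flow} with one large $s$, we obtain $y_0,\dots,y_N\in D$ with affinely independent images under $\Lambda$.

Iterated geodesic coning on $y_0,\dots,y_N$ defines a continuous map from the $N$-simplex to $D$. Its composition with $\Lambda$ is affine and injective. So the $N$-simplex embeds in $Y$, and hence in $X$.
\end{proof}

\section{CAT(0) metrics from expansions}

\subsection{Expansions of a tree}
From now on $W$ is the standard space in which $K$ is regular of side $1$ and the $t$-edges have length $1$.

For $n\geq0$, attach to $K$ two arcs of length $2^{n+1}-1$, one from $a$ to $b$ and one from $c$ to $1$. The resulting complex collapses onto a rose with two petals. Map it to $W/B$ by sending the first arc along $L_1$ from $a$ to $g_1^{2^n}b$, and the second along $L_2$ from $c$ to $g_2^{2^n}$. Both paths begin and end with $t$-edges. So this map is a local isometry, and it induces $\iota\varphi^n$ on fundamental groups. By (\cite{BH}, II.4.14), the universal cover of the complex embeds as a closed convex set $Z_n\subset W$ containing $K$. The group $F$ acts on $Z_n$ through $\iota\varphi^n$.

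The space $Z_n$ is the Cayley tree $T$ of $F$ with every vertex expanded to a tetrahedron. Put $d_n=2^{-n}d$ on $Z_n$. We call {\em gates} the midpoints of the lifted arcs, and we index them by the edges of $T$, for all $n$ at once. The gates cut $Z_n$ into closed {\em cells} $Z_n(f)$, $f\in F$. Each cell has $d_n$-diameter $2$, and any two of its gates are at distance exactly $2$. Consequently the distance $d_n(v,v')$ between two gates does not depend on $n$.

For $(z,z')\in Z_0\times Z_n$ define the continuous function
\[\Phi_n(z,z')=\min_{v \text{ gate}}\big(d_0(z,v)+d_n(v,z')\big).\]

\begin{lem}\label{bounded}
The set $\{\Phi_n\leq4\}$ is convex and contains $Z_0(f)\times Z_n(f)$ for all $f\in F$.
\end{lem}
\begin{proof}
The second assertion holds because cells have diameter $2$.

Suppose that $z\in Z_0(f)$ and $z'\in Z_n(f')$, and that the edge of the gate $v$ separates $f$ from $f'$ in $T$. Then $v$ realizes the minimum. Indeed, let $v'$ be another gate, say on the side of $f'$. Then
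\[d_0(z,v')=d_0(z,v)+d_0(v,v'),\qquad d_n(v',z')\geq d_n(v,z')-d_n(v,v'),\]
and $d_0(v,v')=d_n(v,v')$. The other side is symmetric.

Now let $\Phi_n(z,z')>4$. The indices of the cells containing $z$ span a vertex or an edge of $T$, and so do those for $z'$. These two subtrees are disjoint, so some edge of $T$ separates them. Its gate $v$ realizes the minimum on a whole neighborhood of $(z,z')$. On that neighborhood $\Phi_n$ equals the convex function $d_0(\cdot,v)+d_n(v,\cdot)$.

If a geodesic with endpoints in $\{\Phi_n\leq4\}$ left this set, $\Phi_n$ would be convex on a maximal subinterval where it exceeds $4$. This is absurd, as it equals $4$ at both ends of that subinterval.
\end{proof}

\subsection{Superposing the expansions}
Let $\mathcal W$ be the space of sequences $z=(z_n)_{n\geq0}$ in $W$ at finite distance from $o=(1,1,\dots)$, for the metric
\[d(z,z')^2=\sum_{n\geq0}5^{-n-1}d(z_n,z'_n)^2.\]
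It is a complete CAT(0) space, whose geodesics are taken coordinatewise. Let $F$ act on the $n$-th coordinate through $\iota\varphi^n$. This preserves $\mathcal W$, since $d(1,\iota\varphi^n(f))=O(2^n)$ for each $f$. Let $Y$ be the closed convex hull of the orbit $Fo$.

\begin{prop}\label{Y}
The space $Y$ is a model of $F$ with free action. There is an isometric embedding $j:\sqrt5\,Y\to Y\times W$ with $j(fz)=(\varphi(f),\iota(f))j(z)$.
\end{prop}
\begin{proof}
The $n$-th coordinate of $fo$ lies in $Z_n(f)$. By Lemma \ref{bounded}, every $z\in Y$ therefore satisfies $z_n\in Z_n$ and $\Phi_n(z_0,z_n)\leq4$ for all $n$.

Translate $z$ so that $z_0$ lies in the cell of the identity, and let $v_0$ be a gate of that cell. For each $n$ there is a gate $v$ with $d_0(v_0,v)\leq6$ and $d_n(v,z_n)\leq4$. Hence $d_n(1,z_n)\leq 2+6+4=12$. So $z$ belongs to
\[\{z\in\mathcal W;\ d(1,z_n)\leq12\cdot2^n\text{ for all }n\}.\]
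This set is compact, because $W$ is proper and $\sum5^{-n}4^n<\infty$. Thus the action on $Y$ is cocompact. It is free and proper since $z\mapsto z_0$ is an equivariant Lipschitz map to $Z_0$.

The shift $S(z)=(z_{n+1})_{n\geq0}$ is continuous and affine. It fixes $o$ and satisfies $S(fz)=\varphi(f)S(z)$. So $S^{-1}(Y)$ is closed, convex and contains $Fo$, whence $S(Y)\subset Y$. Finally,
\[5\,d(z,z')^2=d(Sz,Sz')^2+d(z_0,z_0')^2,\]
and we may take $j(z)=(Sz,z_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:group}]
The compact locally CAT(0) space $M=(Y/F)^5\times(W/B)^4$ has fundamental group $R$. We realize each family of relations by two local isometries into $M$.
\begin{enumerate}
\item[(i)] Map $Y/F$, or $W/B$, onto two coordinate slices.
\item[(ii)] Map $2W/B$ diagonally into $(W/B)^4$. Map it also to the first factor $W/B$, by the covering of tori and the covering of circles that induce $\psi$.
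\item[(iii)] Map $\sqrt5\,Y/F$ diagonally into $(Y/F)^5$. Map it also into the first factors $Y/F\times W/B$, by means of $j$.
\end{enumerate}
Attach the nine corresponding cylinders. By Lemma \ref{glue}(2) we obtain a compact locally CAT(0) space, with fundamental group $G$. Its universal cover is a model of $G$. The remaining assertions follow from Section \ref{group} and Proposition \ref{necessary}.
\end{proof}

\subsection{Expansions along nested convex sets}
Let $P$ be a poset whose chains have bounded length. Let $\Omega_P$ be the right-angled Coxeter group generated by $P$, in which comparable elements commute. Its Davis complex $\Sigma_P$ is a CAT(0) cube complex with vertex set $\Omega_P$, whose cubes are labelled by chains of $P$. For $Q\subset P$, the subcomplex $\Sigma_Q$ is convex. The retraction $\Omega_P\to\Omega_Q$ induces a cubical retraction $\Sigma_P\to\Sigma_Q$ (see \cite{D2}).

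Let $X$ be a complete CAT(0) space. Suppose we are given nonempty closed convex sets $C_v\subset X$, $v\in P$, with $C_v\subset C_w$ whenever $v<w$. For a cube $e$ of $\Sigma_P$, put $C_e=C_v$, where $v$ is the least label of $e$. If $e$ is a vertex, put $C_e=X$. We endow
\[U_P=\bigcup_e C_e\times e\subset X\times\Sigma_P\]
with the length metric obtained by gluing these products. Its inclusion in $X\times\Sigma_P$ is $1$-Lipschitz.

The next lemma is the form of the extension step of \cite{AF} that we need. For the reflection trick on nonpositively curved polyhedra, see \cite{Hu}.

\begin{lem}\label{nested}
The space $U_P$ is CAT(0).
\end{lem}
\begin{proof}
Assume first that $P$ is finite and argue by induction, starting from $U_\emptyset=X$. Let $v$ be a minimal element. Put $Q=P\setminus\{v\}$ and $Q'=\{w;\ w>v\}$, so that $Q'$ consists of the other generators commuting with $v$.

Cutting along the hyperplanes labelled $v$ exhibits $\Sigma_P$ as a tree of copies of $\Sigma_Q$, joined by copies of $\Sigma_{Q'}\times[0,1]$. Accordingly $U_P$ is a tree of copies of $U_Q$, joined by copies of
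\[(C_v\times\Sigma_{Q'})\times[0,1].\]
The set $C_v\times\Sigma_{Q'}$ is contained in $U_Q$, because $C_v\subset C_w$ for $w\in Q'$. It is convex in $X\times\Sigma_Q$, so it is isometrically embedded in $U_Q$. Lemma \ref{glue}(1) now applies.

In general, any three points of $U_P$ lie in $U_Q$ for some finite $Q\subset P$. The retraction $\Sigma_P\to\Sigma_Q$ induces a $1$-Lipschitz retraction $U_P\to U_Q$. So $U_Q$ is isometrically embedded in $U_P$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:manifold}}
Embed a finite $17$-dimensional simplicial classifying space of $G$ in $\R^n$, $n\geq35$, and let $N$ be a regular neighborhood of it. Triangulate $\partial N$, and let $P$ be the poset of simplices of the boundary of the universal cover $\widetilde N$. The group $G$ acts freely on $P$, with finitely many orbits of chains.

The order complex of $P$ is a flag triangulation of $\partial\widetilde N$. By the reflection trick (\cite{D1}; \cite{D2}, Section 11.1), $\Omega_P\rtimes G$ acts properly and cocompactly on a contractible $n$-manifold without boundary.

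Let $\Omega'$ be the kernel of the map $\Omega_P\to(\Z/2)^n$ sending each simplex to the basis vector indexed by its dimension. It is $G$-invariant. It is torsion-free, since each finite subgroup of $\Omega_P$ is conjugate into the subgroup generated by a chain. Therefore $\Gamma=\Omega'\rtimes G$ is the fundamental group of a closed aspherical $n$-manifold.

We now construct a model of $\Gamma$. Let $X$ be a model of $G$ and choose an equivariant map $P\to X$, $v\mapsto x_v$. There is $\rho>0$ such that $d(x_v,x_w)\leq\rho$ whenever $v<w$. Let $C_v$ be the closed ball of radius $(1+\dim v)\rho$ about $x_v$. These balls are nested as required, so $U_P$ is CAT(0) by Lemma \ref{nested}.

The group $\Omega_P\rtimes G$ acts isometrically on $U_P$, and acts through $G$ on the first coordinate. It is cocompact on the union of the copies of $X$. The remaining pieces $C_e\times e$ are compact and fall into finitely many orbits. So the action is cocompact.

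A bounded subset of $X$ meets $C_v$ only for $v$ in a finite set $Q$. Hence a ball in $U_P$ about a point $(x,1)$ lies in a bounded part of $X\times\Sigma_Q$, for some finite $Q$. Such a set contains $\gamma(x,1)$ for only finitely many $\gamma$. So the action is proper, and $U_P$ is a model of the finite index subgroup $\Gamma$.

It remains to check the hypothesis of Proposition \ref{necessary}. Suppose that $\omega g\in\Gamma$ centralizes $R^i$, with $\omega\in\Omega'$ and $g\in G$. Projecting to $G$ and using Lemma \ref{centralizer} gives $g\in R_i$, so $\omega$ centralizes $R^i$. The set of generators occurring in a reduced word for $\omega$ depends only on $\omega$. It is thus a finite $R^i$-invariant subset of $P$. As $R^i$ is infinite and acts freely, this set is empty and $\omega=1$. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
The first claim is immediate. A cocompact locally finite complex is finite dimensional, which gives the second.

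The third follows from the finite dimensionality of geodesically complete models (cf.\ \cite{LN}), whose proof we recall. By cocompactness, there is a bound $k$ for the size of $\frac12$-separated sets in closed balls of radius $1$. Let $r\leq1$. Prolonging geodesics from $p$ by the factor $1/r$ turns an $\frac r2$-separated subset of $B(p,r)$ into a $\frac12$-separated subset of $B(p,1)$. So each ball of radius $r$ is covered by $k$ balls of radius $r/2$. The Hausdorff dimension, and hence the covering dimension, is then at most $\log_2k$.
\end{proof}

\section{Variations}\label{variations}

\subsection{Quasiconvex subgroups}
Let $X$ be a model of $\Gamma$. A subgroup is {\em quasiconvex} if the geodesics joining points of one of its orbits stay within bounded distance of that orbit. Hruska \cite{Hr} noted that it is unknown whether such a subgroup is a CAT(0) group. The natural approach is to show that it acts cocompactly on the convex hull of an orbit. Sahattchieve \cite{Sa} did so for $F_m\times\Z^n$ and discusses the general question. We show that this cocompactness can fail, although our example does not decide Hruska's question.

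\begin{thm}
There is a CAT(0) cube complex which is a model of $F_4\times F_4$ and in which the diagonal subgroup is quasiconvex, while every nonempty closed convex set that it preserves is coarsely dense.
\end{thm}

\subsection{Expanding a line instead of a vertex}
Let $K_1$ be a tripod whose leaves $p_1,p_2,p_3$ are at distances $2,3,1$ from its center. Let $K_2=[0,3]\times[0,4]$, with $p_1=(3,0)$, $p_2=(0,4)$ and $p_3=(0,0)$. The distances between marked points are $3,4,5$ in both spaces, and they correspond. However, the midpoint $m_i$ of $[p_1,p_2]$ in $K_i$ is at distance $r_i$ from $p_3$, with $r_1=\frac32<r_2=\frac52$.

Attach a unit loop to $\R/\Z\times K_i$ at each point $(0,p_j)$, and let $X_i$ be the universal cover. It is a CAT(0) cube complex and a model of $F_4$. It consists of blocks $\R\times K_i$ and of {\em loop lines}, meeting at cut points which we again call gates. The {\em standard lines} are the loop lines and the lines $\R\times\{p_j\}$ in the blocks. We identify the gates and the standard lines of $X_1$ with those of $X_2$. Distances between gates then agree.

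\begin{proof}
The set $\Delta\subset X_1\times X_2$ of pairs $(v,v)$, with $v$ a gate, is a finite union of diagonal orbits. The two components of a geodesic between points of $\Delta$ cross the same gates at the same times. In each block they have the same $\R$-coordinate. So the geodesic stays uniformly close to $\Delta$, and the diagonal is quasiconvex.

Let $C$ be the closed convex hull of $\Delta$. Any nonempty invariant closed convex set has a convex neighborhood of finite radius containing $\Delta$, and hence $C$. So it suffices to show that $C$ contains all pairs of gates.

A line $\ell$ in $X_1$ which passes through infinitely many gates in both directions determines a line in $X_2$ through the same gates. We denote it also by $\ell$, and use unit speed. Let $(x_1,x_2)\in C$, and let $\rho_i$ be the unit speed ray from $x_i$ to $\ell(+\infty)$. Then
\begin{equation}\label{eq:rays}
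(\rho_1(\tau),\rho_2(\tau))\in C\quad\text{for all }\tau\geq0,
\end{equation}
since this ray is a limit of segments ending in $\Delta$.

Call $s$ an {\em offset} of $\ell$ if $(\ell(\tau+s),\ell(\tau))\in C$ for some $\tau$. By \eqref{eq:rays} this then holds for all $\tau$. The offsets form a closed interval containing $0$, and oriented lines sharing a half-line have the same offsets.

Suppose that two standard lines meet, or are loop lines attached to the same block. Then a half of the first can be joined to a half of the second to form a line, with either choice of direction on each. Any two standard lines are linked by a chain of such pairs. Hence all standard lines have the same interval $I$ of offsets, and $I=-I$.

Let $s\in I$. In a given block, $C$ contains $((s,p_j),(0,p_j))$ for $j=1,2$. It therefore contains the midpoint $((s,m_1),(0,m_2))$. Apply \eqref{eq:rays} to this point and to the loop line through the gate $(k,p_3)$, where $k$ is a large integer. Comparing the times at which the two rays reach that gate, we find that $I$ contains
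\[\sqrt{k^2+r_2^2}-\sqrt{(k-s)^2+r_1^2}=s+\frac{r_2^2-r_1^2}{2k}+O(k^{-2})>s.\]
So $I$ has no largest element, and $I=\R$.

Finally, any two gates $u,v$ lie on a line that ends in standard half-lines. All offsets occur on this line, so $(u,v)\in C$.
\end{proof}

\end{document}
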